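\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{prob}{Problem}[section]
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\l{\lambda}
\def\e{\varepsilon}

\title{Defining relations of the tame automorphism group in three variables over arbitrary fields and commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all commutative rings $R$ for which Umirbaev's relations define the tame automorphism group $TA_3(R)$. They are the fields, of any characteristic, and the von Neumann regular $\mathbb Q$-algebras. If $R$ is an integral domain of characteristic $0$ which is not a field, then no set of relations of bounded length between elementary automorphisms defines $TA_3(R)$.
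\end{abstract}

\section{Introduction}

Let $R$ be a commutative ring with $1\neq0$ and let $A=R[x_1,x_2,x_3]$. We write an automorphism $\phi$ of the $R$-algebra $A$ as the triple $(\phi(x_1),\phi(x_2),\phi(x_3))$, and we also call such a triple a \emph{frame}. If $\l\in R^*$ and $f\in A$ does not involve $x_i$, the \emph{elementary} automorphism $\s(i,\l,f)$ sends $x_i$ to $\l x_i+f$ and fixes the other variables. Thus $\phi\,\s(i,\l,f)$ differs from $\phi$ in the $i$-th component only. As in \cite{U}, the \emph{tame automorphism group} $TA_3(R)$ is the group generated by the elementary automorphisms.

The product $(kl)=\s(l,-1,x_k)\s(k,1,-x_l)\s(l,1,x_k)$ interchanges $x_k$ and $x_l$. Let $G(R)$ be the abstract group with generators $\s(i,\l,f)$ and relations
\begin{align}
\s(i,\l,f)\,\s(i,\mu,g)&=\s(i,\l\mu,\mu f+g),\label{r1}\\
\s(i,\l,f)^{-1}\s(j,\mu,g)\,\s(i,\l,f)&=\s(j,\mu,\s(i,\l,f)^{-1}(g)),\label{r2}\\
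(kl)^{-1}\s(i,\l,f)\,(kl)&=\s(j,\l,(kl)(f)).\label{r3}
\end{align}
In (\ref{r2}) we require that $i\ne j$ and that $f$ involves neither $x_i$ nor $x_j$. In (\ref{r3}), $x_j=(kl)(x_i)$.

Umirbaev \cite{U} proved that the natural map $G(R)\to TA_3(R)$ is an isomorphism if $R$ is a field of characteristic $0$. Wright \cite{W} deduced that $TA_3(R)$ is then an amalgam of three subgroups, and Lamy \cite{L} gave another proof in terms of a simplicial complex. These results rest on the reduction theory of Shestakov and Umirbaev \cite{SU}, and they underlie the geometric study of the group by Lamy and Przytycki \cite{LP1,LP2}. Recently Kuroda \cite{K} extended the reduction theorem to characteristic $p\geq7$. For coefficient rings, the closest result known to us is linear: Wendt \cite{We} showed that homotopy invariance fails for the homology of elementary groups of rank two over integral domains which are not fields.

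In this paper we prove that (\ref{r1})--(\ref{r3}) define $TA_3(F)$ for \emph{every} field $F$ (Theorem \ref{field}). We then find the exact range of validity of this presentation: \emph{the relations define $TA_3(R)$ if and only if $R$ is a field or a von Neumann regular $\mathbb Q$-algebra} (Theorem \ref{ring}). For example, they suffice over $\mathbb F_2$ and $\mathbb Q\times\mathbb Q$, but not over $\mathbb F_2\times\mathbb F_2$, $\mathbb Q[t]/(t^2)$ or $\mathbb Z$. Over $\mathbb Z$ and $\mathbb C[t]$ the failure cannot be repaired by adding finitely many families of the same kind: \emph{if $R$ is a domain of characteristic $0$ which is not a field, then $TA_3(R)$ is not defined by relations of bounded length in the elementary automorphisms} (Theorem \ref{long}). We do not settle this last question in positive characteristic.

The proof over fields does not use reduction theory. We work with the monomial valuations of \cite{LP2} and study the sublevel sets of the function $\deg_\a P/(\a_1+\a_2+\a_3)$, where $P$ is a fixed polynomial written in a variable frame. The main local statement is modelled on the Koll\'ar--Shokurov connectedness principle, but its proof is elementary.

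Section 2 describes the stabilizers of weighted degrees, and Section 3 contains the local statement. Fields are treated in Section 4, commutative rings in Section 5, and relations of bounded length in Section 6.

\section{Weighted degrees and their stabilizers}

In Sections 2--4 the coefficient ring is an arbitrary field $F$, and $G=G(F)$. We use two known facts, neither of which involves the characteristic.

\smallskip
(F1) \emph{The elements $(kl)$ generate a copy of $S_3$ in $G$. The subgroup $L\subseteq G$ generated by the affine elementary automorphisms embeds in $TA_3(F)$} \cite[Lemmas 4.1, 4.2]{U}.

(F2) \emph{The group $\mathrm{Aut}\,F[x,y]$ is the amalgamated product of its affine and triangular subgroups} \cite{vdK}. \emph{The group $GL_2(F[x])$ is the amalgamated product of $GL_2(F)$ and its triangular subgroup} (Nagao, see \cite[II.1.6]{Se}).
\smallskip

For $\xi\in\mathbb R^3$, let $\deg_\xi$ be the degree with $\deg_\xi x_i=\xi_i$, and put $|\xi|=\xi_1+\xi_2+\xi_3$. A \emph{weight} is a nonzero vector $\a$ with nonnegative entries. We call $\s(i,\l,f)$ \emph{$\a$-admissible} if $\deg_\a f\leq\a_i$. Let $G_\a\subseteq G$ be generated by the $\a$-admissible generators.

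\begin{lm}\label{stab}
$(a)$ $G_\b\subseteq G_\a$ for all weights $\b$ close to $\a$.

$(b)$ $G_\a$ maps isomorphically onto the group $M_\a$ of automorphisms preserving $\deg_\a$.
\end{lm}

\begin{proof}
(a) The monomials $m$ with $\deg_\a m>\a_i$ are the multiples of finitely many of them. Hence they all satisfy $\deg_\b m>\b_i$ when $\b$ is close to $\a$.

(b) By (\ref{r3}) we may assume $\a_1\geq\a_2\geq\a_3$. Let $T\subseteq G$ be generated by the $\s(i,\l,f)$ with $f\in F[x_j:j>i]$. By (\ref{r1}) and (\ref{r2}), each element of $T$ is a product of three such generators with $i=1,2,3$. So $T$ embeds in $TA_3(F)$, and an element of $T$ with affine image lies in $L$. This settles the case $\a_1>\a_2>\a_3$, where $M_\a$ is triangular and $G_\a\subseteq T$.

In general, let $N\subseteq T$ be generated by the admissible $\s(i,1,f)$ such that $\a_i>0$ and $f$ involves only variables of weight less than $\a_i$. By (\ref{r1}) and (\ref{r2}), $N$ is normal in $G_\a$.

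If $\a_3>0$, then $M_\a$ is the product of the image of $N$ and the group of graded linear maps, and $G_\a\subseteq NL$. So $G_\a\to M_\a$ is onto, and its kernel lies in $L$ and is trivial.

It remains to consider $\a=(1,0,0)$ and $\a=(1,1,0)$. In the first case let $G'$ be generated by the $\s(2,\l,q(x_3))$ and $\s(3,\l,q(x_2))$, and put $D=\{\s(1,\l,0)\}$. In the second case let $G'$ be generated by the $\s(1,\l,q(x_3)x_2)$ and $\s(2,\l,q(x_3)x_1)$, and put $D=\{\s(3,\l,\mu):\mu\in F\}$. Then $G_\a=NG'D$, and the image of $G'$ is $\mathrm{Aut}\,F[x_2,x_3]$ or $GL_2(F[x_3])$, respectively. Every element of $M_\a$ factors uniquely through the images of $N$, $G'$ and $D$. Finally, $G'$ is generated by $G'\cap L$ and $G'\cap T$. These are lifts of the two factors in (F2) which agree on their intersection. Hence $G'$ embeds.
\end{proof}

\section{On the connectedness of negative directions}

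Fix a weight $\a$ and grade $A$ by $\deg=\deg_\a$. In this section all frames $y=(y_1,y_2,y_3)$ are \emph{homogeneous}, that is, $y_i$ is homogeneous of degree $\a_i$.

A \emph{direction} is a function $\nu=\deg_\xi\circ\, y^{-1}$, where $\xi\in\mathbb R^3$ and $\xi_i\geq0$ whenever $\a_i=0$. We say that $y$ \emph{carries} $\nu$. The pairs $(\a_i,\xi_i)$ are the bidegrees of the generators of the associated bigraded polynomial algebra, so $\nu$ determines them up to order. Put $|\nu|=|\xi|$.

Fix a nonzero homogeneous polynomial $Q$ of degree $c|\a|$, where $c>0$, and put
\[
\chi(\nu)=\nu(Q)-c|\nu|.
\]
We call $\nu$ \emph{negative} if $\chi(\nu)<0$. We may add a multiple of $\a$ to $\xi$, or multiply $\xi$ by a positive number. This changes neither the sign of $\chi$ nor the set of frames carrying the direction, and we do it freely. Two frames are \emph{linked} if they are joined by a chain of frames in which any two neighbours carry a common negative direction.

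\begin{pr}\label{local}
If $\chi(\nu)<0$ and $\chi(\nu')\leq0$, then some frame carrying $\nu'$ is linked to the frames carrying $\nu$.
\end{pr}

We assume $\a_1\geq\a_2\geq\a_3$ and prove this in Lemmas \ref{small}--\ref{bound}. Note that either of $\nu,\nu'$ may be replaced by a negative direction carried by the same frame. The first lemma is a convexity argument of the kind used by Kempf \cite{Ke}.

\begin{lm}\label{small}
Proposition \ref{local} holds if $\a_1<\a_2+\a_3$.
\end{lm}

\begin{proof}
A monomial of degree $\a_1$ or $\a_2$ is $x_1$, $x_2$ or a power of $x_3$. Since $\a_1-\a_2<\a_3$, there is at most one such power $x_3^b$. Put $b=1$ if there is none. Let $w=x_3^b$ and $V=Fx_1+Fx_2+Fw$.

Each graded real filtration of $V$ has an adapted homogeneous basis containing $w$. Indeed, in any adapted basis we can put $w$ in place of a vector of largest weight among those occurring in $w$. Thus directions correspond bijectively to these filtrations. Writing $Q=\sum_{0\le r<b}x_3^rQ_r$ with $Q_r\in F[x_1,x_2,w]$, we get
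\[
\chi(\nu)=\max_r\Big(\frac rb\,\nu(w)+\nu(Q_r)\Big)+c\Big(1-\frac1b\Big)\nu(w)-c\sum_i\nu(v_i)
\]
for any adapted basis $v_1,v_2,v_3$.

Choose a homogeneous basis adapted to both $\nu$ and $\nu'$. Interpolating its weights linearly gives directions $\nu_\tau$, $0\leq\tau\leq1$. The formula shows that $\chi(\nu_\tau)$ is convex in $\tau$, hence negative for $\tau<1$. The interval splits into finitely many closed intervals, on each of which one frame carries $\nu_\tau$. These frames are linked.
\end{proof}

Now let $\a_1\geq\a_2+\a_3$ and $\a_3>0$. Put $B=F[x_2,x_3]$ and $n=\deg_{x_1}Q$. Then
\begin{equation}\label{n2c}
n\leq c|\a|/\a_1\leq 2c.
\end{equation}
Up to a scalar, the first component of a frame is a polynomial $y\in x_1+B$. The other two components form a frame of $B$, and we call them \emph{base coordinates}. If $p,p'$ are nonproportional base coordinates of degrees $\b,\b'$, then one of the following holds:
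\begin{itemize}
\item[(i)] $p,p'$ form a frame of $B$ in some order, and $\b+\b'=\a_2+\a_3$;
\item[(ii)] $\b=\b'=\a_2=b\a_3$ for an integer $b\geq2$, and $Fp+Fp'=Fx_2+Fx_3^b$.
\end{itemize}
In both cases every nonzero homogeneous $f\in B$ satisfies
\begin{equation}\label{bez}
\b\ord_pf+\b'\ord_{p'}f\leq\deg f.
\end{equation}

For $s\in\mathbb R$ and $f_j\in B$, define
\[
o_{y,p,s}\Big(\sum y^jf_j\Big)=\min_j\,(sj+\ord_pf_j),
\]
and put $o_{y,p,\infty}=\ord_y$. The directions $0$ and $\deg_{x_1}$ are carried by every frame. Every other direction can be brought to the form $-o_{y,p,s}$. Note that
\begin{equation}\label{same}
o_{y,p,s}=o_{y',p,s}\quad\text{if }\ \ord_p(y-y')\geq s.
\end{equation}

Factor $Q=q\prod_{j=1}^n(x_1-\rho_j)$ over an algebraic closure of $F(x_2,x_3)$, and extend $\ord_p$ to this closure. Let $y(\rho)$ be the result of substituting $\rho$ for $x_1$ in $y$. For finite $s$,
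\[
E(s):=-\chi(-o_{y,p,s})=\ord_pq+\sum_j\min(s,\ord_py(\rho_j))-c(s+1).
\]
We say that $\rho_j$ lies in the \emph{disc} of $o_{y,p,s}$ if $\ord_py(\rho_j)\geq s$. If $N(s)$ is the number of such roots, counted with multiplicity, then the left derivative of $E$ at $s$ is $N(s)-c$.

\begin{lm}\label{root}
Let $o=o_{y,p,s}$ and $o'=o_{y',p',s'}$, where $y\neq y'$, the coordinates $p,p'$ are not proportional, and $0<s,s'<\infty$. Suppose that $\chi(-o)<0$, $\chi(-o')\leq0$, and each of the two discs contains at least $c$ roots. Then some root of $Q$ belongs to $B$ and lies in both discs.
\end{lm}

\begin{proof}
\emph{Step 1: $Q$ has a root in $F(x_2,x_3)$ of multiplicity greater than $c$.}

In case (i) put $r=0$ and $Q_1=Q$. In case (ii), $\a_1/\a_3$ is an integer because $y\ne y'$; let $r$ be its remainder modulo $b$. Put $z=y/x_3^r$ and $z'=y'/x_3^r$, so that $z-z'\in F[p,p']$. In case (ii), homogeneity gives $Q=x_3^kQ_1$ with $k\geq0$ and $Q_1\in F[z,p,p']$.

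For homogeneous $f\ne0$ put
\[
\delta(f)=\b o(f)+\b'o'(f)-\deg f,\qquad\text{and let }\ \Delta=\b s+\b's'-\deg z.
\]
Since $\b+\b'-\a_2-\a_3\geq r\a_3$, the hypotheses give
\[
\delta(Q_1)\geq\delta(Q)>c\big(\b(s+1)+\b'(s'+1)-|\a|\big)\geq c\Delta .
\]
Let $\Lambda=F[p^{\pm1},p'^{\pm1}]$. Then $\delta\leq0$ on the homogeneous elements of $\Lambda$, and $\delta=0$ on its units.

We now use the reduction familiar from the Birkhoff--Grothendieck splitting theorem. Let $u_1,u_2$ be a homogeneous basis of $\Lambda+\Lambda z$, with determinant $D$. Put $\delta_i=\delta(u_i)$ and order the basis so that $\delta_1\geq\delta_2$. The numbers
\[
d=s+o(D)-o(u_1u_2),\qquad d'=s'+o'(D)-o'(u_1u_2)
\]
are nonnegative, and $\delta_1+\delta_2=\Delta-\b d-\b'd'$. Moreover, $d=0$ exactly when the $o$-initial forms of $u_1,u_2$ are linearly independent over $\Lambda$, and likewise for $d'$. As $d\in\mathbb Z+\{0,\pm s\}$ and $d'\in\mathbb Z+\{0,\pm s'\}$, we can choose the basis with $\b d+\b'd'$ minimal.

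Suppose $d>0$. The coefficients of the initial forms are monomials, so $u_2$ and $\mu u_1$ have the same $o$-initial form for some unit $\mu\in\Lambda$. Since $\delta(\mu u_1)\geq\delta_2$, we get $o'(\mu u_1)\geq o'(u_2)$. Replacing $u_2$ by $u_2-\mu u_1$ decreases $d$ and does not increase $d'$. This is a contradiction. Hence $d=0$, and similarly $d'=0$.

Write $Q_1=\sum q_ju_1^ju_2^{n-j}$ with homogeneous $q_j\in\Lambda$. By the independence of the initial forms, $o(Q_1)$ and $o'(Q_1)$ are the minima of the values on the summands. Therefore
\begin{equation}\label{jj}
c(\delta_1+\delta_2)<\delta(Q_1)\leq j\delta_1+(n-j)\delta_2\qquad\text{whenever }q_j\neq0 .
\end{equation}
If $\delta_2<0$, the same argument applied to the polynomial $1$ shows that $1\in\Lambda u_1$. Then $\delta_1=0$ and $q_0\neq0$, and (\ref{jj}) contradicts $n\geq c$. So $\delta_2\geq0$. Now (\ref{n2c}) and (\ref{jj}) give $j>c$ whenever $q_j\ne0$. Since $\deg_zQ_1=n$, the factor $u_1$ involves $z$. This proves Step 1.

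\emph{Step 2.} Let $\rho$ be this root and $l>c$ its multiplicity. By (\ref{n2c}), $\rho$ lies in both discs. Write $Q=u^lS$, where $u=h(x_1-\rho)$ is irreducible in $A$ and $h\in B$ is homogeneous of degree $\eta$. We must show that $\eta=0$, so suppose $\eta>0$.

Since $s,s'>0$, neither $p$ nor $p'$ divides $h$. Hence $o(u)=s$ and $o'(u)=s'$. The nonzero polynomials $hy(\rho)$ and $hy'(\rho)$ have degree $\a_1+\eta$, so
\begin{equation}\label{sb}
\b s\leq\a_1+\eta,\qquad \b's'\leq\a_1+\eta.
\end{equation}
The nonzero polynomial $h^{n-l}S(\rho)\in B$ has degree $c|\a|-l\a_1-(2l-n)\eta$. Its order at $p$ is at least $o(S)>c-(l-c)s$, and its order at $p'$ is at least $c-(l-c)s'$. By (\ref{bez}) and (\ref{sb}),
\begin{equation}\label{in1}
c(\b+\b'-\a_2-\a_3)+(2c-n)\eta<(l-c)\a_1.
\end{equation}
On the other hand $h^l$ divides $q$, so $(n-c)\a_1+l\eta\leq c(\a_2+\a_3)$. In particular $\eta\leq\a_1$, and therefore $(l-c)\a_1\leq c(\a_2+\a_3)-n\eta$. With (\ref{in1}) this gives
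\[
\b+\b'+2\eta<2(\a_2+\a_3).
\]
In case (i) we have $\eta\geq\a_2$, because $h$ is prime to $pp'$. In case (ii) we have $\eta\geq\a_3$. Both contradict the last inequality.
\end{proof}

\begin{lm}\label{large}
Proposition \ref{local} holds if $\a_1\geq\a_2+\a_3$ and $\a_3>0$.
\end{lm}

\begin{proof}
If $n<c$, then all frames carry the negative direction $\deg_{x_1}$. So let $n\geq c$, $\nu=-o_{y,p,s}$ and $\nu'=-o_{y',p',s'}$. If $-\ord_y$ is negative, so is $-o_{y,p,s}$ for large $s$; thus we may assume $s<\infty$. If $s'=\infty$, we take $p'=p$.

\emph{Step 1: reduction to $y=y'$.} As long as $N(s)\leq c$, we can decrease $s$ without decreasing $E(s)$. Either (\ref{same}) becomes applicable, or we arrive at a disc with more than $c$ roots. If the disc of $\nu'$ has fewer than $c$ roots, then $s'<\infty$, and decreasing $s'$ makes $\nu'$ negative. Again, either (\ref{same}) becomes applicable, or we arrive at a disc with at least $c$ roots.

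By (\ref{n2c}), the two discs now have a common root. If $p,p'$ are proportional, this gives $\ord_p(y-y')\geq\min(s,s')$, and (\ref{same}) applies. It also applies if $s\leq0$ or $s'\leq0$. In the remaining case Lemma \ref{root} lets us replace both $y$ and $y'$ by $x_1-\rho$.

\emph{Step 2: $y=y'$.} One frame carries both directions, unless $p,p'$ are as in (ii). In that case write $Q=\sum y^jf_j$. If $f_j\neq0$, then $sj+\ord_pf_j>c(s+1)$ and $s'j+\ord_{p'}f_j\geq c(s'+1)$. Adding these and using (\ref{bez}), we get
\[
\big(\a_2(s+s')-\a_1\big)(j-c)>c(\a_2-\a_3)>0.
\]
So $j-c$ has the same strict sign for all such $j$. Since $j=n\geq c$ occurs, this sign is positive. Hence $-\ord_y$ is negative, and it links the two frames.
\end{proof}

\begin{lm}\label{bound}
Proposition \ref{local} holds if $\a_3=0$.
\end{lm}

\begin{proof}
\emph{Case 1: $\a_1>\a_2>0$.} Up to scalars, the frames are $(y,x_2,x_3+\mu)$ with $y\in x_1+B$ and $\mu\in F$. The inequality (\ref{n2c}) still holds. The vector $\xi=(-s,0,1)$ gives the direction $-o_{y,p,s}$ with $-\deg_{x_3}$ in place of $\ord_p$, and the formula for $E$ changes only by a constant. The proof of Lemma \ref{large} for $p=p'$ applies word for word.

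\emph{Case 2: $\a=(1,1,0)$.} The directions with $\xi_3=1$, taken modulo $\a$, are the points of the Bruhat--Tits tree of $V=F(x_3)x_1+F(x_3)x_2$ for the valuation $-\deg_{x_3}$. A frame $y$ carries a line of this tree, and every edge lies on such a line \cite[II.1.6]{Se}. The two ends of the line correspond to the remaining directions $-\ord_{y_1}$ and $-\ord_{y_2}$.

Any segment of the tree is obtained by varying the weights of a basis $v_1,v_2$ of $V$. Along it $\nu(Q)$ is convex and $|\nu|=\nu(v_1v_2)-\deg_{x_3}\det(v_1,v_2)+1$ is affine. So $\chi$ is convex on the tree.

After a small perturbation, $\nu$ lies in the tree. If $\nu'$ does too, then $\chi<0$ on $[\nu,\nu')$, and we are done. If $\nu'=-\ord_{y_1}$, then for $\xi=(-\tau,0,1)$ and large $\tau$ the slope of $\chi$ is $\chi(\nu')\leq0$. By convexity, $\chi<0$ on the whole ray from $\nu$ to this end, and we are done again.

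\emph{Case 3: $\a=(1,0,0)$.} Here $Q=x_1^ch$ with $h\in B$. Normalize $\xi_1=0$ and $\xi_2+\xi_3=1$, so that $\chi(\nu)=\nu(h)-c$. The directions with $\xi_2,\xi_3>0$ form the tree $\mathbf X_2$ of \cite{LP2}. Each frame carries a line of it, whose ends are the directions with $\xi_2\xi_3=0$. We may assume that $\nu$ lies in the tree. By (F2), finitely many lines cover the path from $\nu$ to $\nu'$. It suffices to show that $\chi<0$ on $[\nu,\nu')$.

Suppose not, and let $\nu_*$ be the first point where $\chi$ attains its maximum on the path. It is an inner point, and $c_*=\nu_*(h)\geq c$. The graded algebra of $B$ for $\nu_*$ is a polynomial algebra whose generators have degrees $\xi_2,\xi_3$. Let $\bar h$ be the leading form of $h$ in it. A germ of a line leaving $\nu_*$ is determined by the homogeneous coordinate $p$ whose weight decreases. The derivative of $\chi$ along this germ has the sign of $c_*-\ord_p\bar h$.

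The two germs of our path thus give nonproportional coordinates $p,p'$ with $\ord_p\bar h>c_*$ and $\ord_{p'}\bar h\geq c_*$. As in (i) and (ii), their degrees add up to at least $\xi_2+\xi_3=1$. This is impossible, since $\bar h$ has degree $c_*$.
\end{proof}

\section{Defining relations over an arbitrary field}

Fix $0\ne P\in A$, and let $\Sigma$ be the triangle of weights with $|\a|=1$. For $g\in G$ and $\a\in\Sigma$ put
\[
\Phi(g,\a)=\deg_\a(g^{-1}P).
\]
This function is convex in $\a$ and constant on each coset $gG_\a$.

A \emph{move} is a passage from $g$ to $g\s$, where $\s$ is a generator, or to $g\pi$, where $\pi\in S_3$. Its \emph{height} is the minimum of $\Phi(g,\a)$. In the first case the minimum is taken over the $\a\in\Sigma$ for which $\s$ is admissible, and in the second case over all of $\Sigma$. For $c>0$ let $\Gamma_c$ be the graph whose vertices are the $g\in G$ with $\min_\a\Phi(g,\a)<c$ and whose edges are the moves of height less than $c$. If $\Phi(g,\a)<c$, then $gG_\a$ lies in one component of $\Gamma_c$.

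\begin{lm}\label{level}
Two vertices of $\Gamma_c$ which are joined by moves of height at most $c$ lie in the same component.
\end{lm}

\begin{proof}
Let $C$ be the component of the first vertex. Call a pair $(g,\a)$ \emph{attached} if $gG_\a$ meets $C$. This property is preserved when $g$ is multiplied on the right by an $\a$-admissible generator. By (\ref{r3}), it is also preserved when $g$ is multiplied by a permutation and $\a$ is permuted accordingly. So it suffices to prove that, for fixed $g$, it does not depend on the point $\a$ of the convex set $\{\Phi(g,\cdot)\leq c\}$.

Take a segment in this set. By Lemma \ref{stab}(a), its attached points form a closed subset. We show that this subset is open. Let $(g,\a)$ be attached. If $\Phi(g,\a)<c$, then $g\in C$ and there is nothing to prove. Otherwise, let $Q$ be the $\a$-leading form of $g^{-1}P$, which has degree $c$. We identify $G_\a$ with $M_\a$ and use the language of Section 3.

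If $y$ is a homogeneous frame and $\nu=\deg_\xi\circ\,y^{-1}$, then
\[
\deg_{\a+\e\xi}\big((gy)^{-1}P\big)-c|\a+\e\xi|=\e\chi(\nu)\qquad\text{for small }\e>0.
\]
By convexity, $gy$ is a vertex of $\Gamma_c$ if and only if $y$ carries a negative direction. Suppose that $y'$ also carries $\nu$. Then, for some permutation $\pi\in G_\a$ and all small $\e>0$, the automorphism $y^{-1}y'\pi$ preserves $\deg_{\a+\e\xi}$. By Lemma \ref{stab},
\begin{equation}\label{tr}
y^{-1}y'\pi\in G_{\a+\e\xi}.
\end{equation}
In particular, if $gy\in C$ and $y'$ is linked to $y$, then $gy'\in C$.

Choose $m\in G_\a$ with $gm\in C$, and let $y$ consist of the leading forms of the components of $m$. Then $y^{-1}m\in G_\b$ for all $\b$ close to $\a$. Some of these $\b$ satisfy $\Phi(gm,\b)<c$, so $gy\in C$.

Now let $\xi$ point from $\a$ into the segment. Then $\chi(\deg_\xi)\leq0$. By Proposition \ref{local}, some homogeneous frame $y'$ with $gy'\in C$ carries $\deg_\xi$. Applying (\ref{tr}) to the frames $\mathrm{id}$ and $y'$, we see that $(g,\a+\e\xi)$ is attached for small $\e>0$.
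\end{proof}

\begin{pr}\label{conn}
Any two vertices of $\Gamma_c$ lie in the same component.
\end{pr}

\begin{proof}
The height of the move from $g$ to $g\s(i,\l,f)$ depends only on $i$ and on the supports of $g^{-1}P$ and $f$. Say that a finite set of monomials is dominated by another if each monomial of the first divides a monomial of the second. The height is monotone for this relation in both supports. By the lemmas of Dickson and Higman \cite{H}, domination is a well-quasi-ordering. A move by a permutation has the same height as the move by $\s(1,1,0)$. Hence the set of all heights is well ordered.

Among the sequences of moves joining the two vertices, choose one for which the maximum $c'$ of $c$ and all its heights is least. By Lemma \ref{level}, the vertices are joined by moves of height less than $c'$. So $c'=c$, and these moves are edges of $\Gamma_c$.
\end{proof}

\begin{theor}\label{field}
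For every field $F$, the relations (\ref{r1})--(\ref{r3}) are defining relations of $TA_3(F)$.
\end{theor}

\begin{proof}
Take $P=x_1x_2x_3(x_1+x_2+x_3)$ and $c=7/5$. Suppose $\Phi(g,\a)<c$, and let $b_1,\dots,b_4$ be the $\a$-degrees of the four factors of $g^{-1}P$. Any three of these factors have linearly independent linear parts, so any three $b_j$ add up to at least $|\a|=1$. Hence all $b_j<2/5$. Every variable occurs in some factor, so all $\a_i<2/5$, and therefore all $\a_i>1/5$. It follows that the factors have total degree $1$. Thus every vertex of $\Gamma_c$ acts on $A$ as an affine automorphism.

Let $g\in G$ act trivially on $A$. Both $1$ and $g$ are vertices of $\Gamma_c$, since $\Phi=4/3$ at the centre of $\Sigma$. By Proposition \ref{conn} they are joined by a path in $\Gamma_c$, and all generators occurring in this path are affine. So $g\in L$, and $g=1$ by (F1).
\end{proof}

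\section{Defining relations over commutative rings}

Recall that a commutative ring is von Neumann regular if and only if it is reduced and has Krull dimension $0$.

\begin{theor}\label{ring}
The relations (\ref{r1})--(\ref{r3}) are defining relations of $TA_3(R)$ if and only if $R$ is a field or a von Neumann regular $\mathbb Q$-algebra.
\end{theor}

We prove sufficiency first, and then construct three obstructions. For distinct $i,j,l$ and $a\in R$, the relations (\ref{r1}) and (\ref{r2}) give
\begin{align}
\s(j,1,aq(x_i))&=\s(j,1,ax_l)\,\s(l,1,q(x_i))^{-1}\s(j,1,ax_l)^{-1}\s(l,1,q(x_i)),\label{comm}\\
\s(i,1,q(x_j+ax_l))&=\s(j,1,ax_l)\,\s(i,1,q(x_j))\,\s(j,1,ax_l)^{-1}.\label{conj}
\end{align}
The commutator (\ref{comm}) goes back to Smith \cite{Sm}. Over a field of characteristic $0$, the powers of $x_j+ax_l$, with $a$ in any infinite set, span all polynomials in $x_j,x_l$.

\begin{lm}\label{vnr}
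If $R$ is a von Neumann regular $\mathbb Q$-algebra, then $G(R)\to TA_3(R)$ is injective.
\end{lm}

\begin{proof}
Let $e$ be an idempotent, let $e'=1-e$, and let $G_e\subseteq G(R)$ be generated by the $\s(i,e'+e\l,ef)$. We claim that $G_e$ commutes with $G_{e'}$. By (\ref{conj}), $G_e$ is generated by diagonal elements and by elements $u=\s(i,1,eq(x_j))$. The diagonal elements of either group commute with the other group by (\ref{r1}) and (\ref{r2}). By the same relations, $u$ commutes with $u'=\s(i',1,e'q'(x_{j'}))$ unless $(i',j')=(j,i)$. In that case (\ref{comm}), with $a=e'$, writes $u'$ as a product of elements commuting with $u$. This proves the claim.

It follows that $(kl)$ is the product of the corresponding words in $G_e$ and $G_{e'}$, and that the relations of $G(eR)$ hold in $G_e$. We obtain a surjection $G(eR)\times G(e'R)\to G(R)$. The two projections provide its inverse.

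Let $g\in G(R)$ act trivially, and let $\mathfrak m$ be a maximal ideal. The field $R/\mathfrak m$ is the direct limit of the rings $eR$ over the idempotents $e\notin\mathfrak m$. By Theorem \ref{field}, $g$ becomes trivial in $G(eR)$ for one of them. Finitely many such idempotents generate the unit ideal. Refining them, we get $R=\prod e_iR$ with $g$ trivial in each $G(e_iR)$. Hence $g=1$.
\end{proof}

The first obstruction comes from inexact differential forms. For a different use of such forms in positive characteristic, see \cite{BS}.

\begin{lm}\label{zd}
Suppose that $tt'=0$, $t'\ne0$ and $t\notin nR$ for some integer $n\geq2$. Then $G(R)\to TA_3(R)$ is not injective.
\end{lm}

\begin{proof}
Let $D$ be generated by the $\s(2,\l,q(x_3))$ and $\s(3,\l,q(x_2))$. Let $E$ be the module of those $f\in R[x_2,x_3]$ for which $f\,dx_2\wedge dx_3$ is exact. It is $D$-invariant and contains $R[x_2]$ and $R[x_3]$. In every element of $E$, the coefficient of $(x_2x_3)^{n-1}$ lies in $nR$. Consider the subgroups
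\[
H=\{\s(1,\l,f):f\in R[x_2,x_3]\}\,D,\qquad H_0=\{\s(1,\l,f):f\in E\}\,D
\]
of $TA_3(R)$, and form the amalgamated product $\widehat G=TA_3(R)*_{H_0}H$.

Send $\s(1,\l,f)$ to its copy in the second factor. Extend this to all generators by conjugating with permutations from the first factor. This is well defined because $(23)\in H_0$. A generator whose polynomial involves at most one variable goes to its copy in the first factor. So (\ref{r3}) holds in $\widehat G$, while (\ref{r1}) and (\ref{r2}) become relations in $H$ after conjugation by a permutation. We obtain a homomorphism $G(R)\to\widehat G$.

The automorphisms $\s(1,1,t(x_2x_3)^{n-1})$ and $\s(2,1,t'x_1)$ commute. Their images lie in different factors of $\widehat G$ and outside $H_0$, so the images do not commute.
\end{proof}

\begin{lm}\label{nil}
Suppose that $t^2=0$ and $mt\neq0$ for all integers $m\geq1$. Then $G(R)\to TA_3(R)$ is not injective.
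\end{lm}

\begin{proof}
We use the Polyakov--Wiegmann cocycle $b(M,N)=\tr(M^{-1}dM\wedge dN\,N^{-1})$ on $GL_3(A)$, with values in $\Omega^2_{A/R}$. The Leibniz rule gives
\[
b(M,N)+b(MN,N')=b(M,NN')+b(N,N').
\]
Let $J_\phi=(\partial\phi(x_i)/\partial x_j)$, so that $J_{\phi\psi}=\phi(J_\psi)J_\phi$, and put $\kappa(\phi,\psi)=b(\phi(J_\psi),J_\phi)$. Then
\[
(\omega,\phi)(\omega',\psi)=(\omega+\phi(\omega')+\kappa(\phi,\psi),\,\phi\psi)
\]
is a group law on $\Omega^2_{A/R}\times TA_3(R)$.

The form $\kappa(\phi,\psi)$ vanishes in three situations: if $\phi$ or $\psi$ is affine, if both are triangular for the same ordering of the variables, and if both are congruent to $\mathrm{id}$ modulo $t$. By the first two, $\s\mapsto(0,\s)$ respects (\ref{r1})--(\ref{r3}).

For $h\in\mathbb Z[x_1,x_2,x_3]$ put $\theta_h=(x_1+t\,\partial h/\partial x_2,\ x_2-t\,\partial h/\partial x_1,\ x_3)$. Then $\theta_h\theta_{h'}=\theta_{h+h'}$. For $f\in\mathbb Z[x_1,x_3]$, $m\in\mathbb Z$ and $d\ge1$,
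\begin{equation}\label{ham}
\theta_{m(x_2+f)^d}=\s(2,1,f)\,\s(1,1,mdt\,x_2^{d-1})\,\s(2,1,f)^{-1}.
\end{equation}
Let $Y=x_2+x_1x_3$. For some $m\geq1$ we have $mY^3=\sum m_j(x_2+f_j)^{d_j}$, with integers $m_j$ and integral linear forms $f_j$ in $x_1,x_3$. So (\ref{ham}) gives two words for $\theta=\theta_{mY^3}$.

The word built from the $f_j$ lifts to $(0,\theta)$. The other word is $u\tau u^{-1}$, where $u=\s(2,1,x_1x_3)$ and $\tau=\s(1,1,3mt\,x_2^2)$. It lifts to $(\omega,\theta)$, where
\[
\omega=\kappa(u,\tau)-\kappa(\theta,u)=6mt\,dY\wedge dx_3-6mt\,dx_3\wedge dY=12mt\,dY\wedge dx_3\neq0 .
\]
Hence the two words differ in $G(R)$.
\end{proof}

The third obstruction is a winding number. Let $K$ be a field. Call a nonzero polynomial in $K[x_1,x_2,x_3]$ \emph{invariant} if it is fixed by a nontrivial action of the additive group defined over an extension of $K$. For example, any nonzero polynomial in two components of a frame is invariant. The next lemma is essentially due to Derksen, Hadas and Makar-Limanov \cite{DHM}.

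\begin{lm}\label{inv}
Let $P$ be invariant.

$(a)$ An action of the additive group which fixes $P$ fixes all its factors.

$(b)$ Let $O$ be a valuation ring of $K$, and scale $P$ so that its coefficients generate the unit ideal of $O$. Then its reduction over the residue field is invariant.

$(c)$ The leading form of $P$ for any integer weights is invariant. So is its leading monomial for any monomial order.
\end{lm}

\begin{proof}
Write the action as $x_i\mapsto x_i+\sum_{r\geq1}s^rh_{ir}$. The degree in $s$ is additive on products, which gives (a). For (b), pass to an algebraically closed valued extension. Rescale $s$ so that the $h_{ir}$ are integral and do not all reduce to zero, and reduce the action. For (c), apply (b) to $P(\tau^{-\xi_1}x_1,\tau^{-\xi_2}x_2,\tau^{-\xi_3}x_3)$ over $K(\tau)$. A leading monomial is a leading form for suitable $\xi\in\mathbb Z^3$.
\end{proof}

Fix $z=(z_1,z_2,z_3)\in TA_3(K)$. Order the monomials in the $z_i$ by total degree, and then lexicographically with $z_3>z_1>z_2$. For a frame $f$, let $[f]$ be the $K$-span of $1,f_1,f_2,f_3$. For a space $V$ of polynomials, let $S(V)$ be the set of those $i$ for which $z_i$ divides the leading monomial of some element of $V$.

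\begin{lm}\label{sper}
If $[f]\neq[z]$, then $S([f])\neq\{1,2,3\}$.
\end{lm}

\begin{proof}
After a linear change, the leading monomials of the $f_i$ are distinct. Suppose that together they involve all three variables. By Lemma \ref{inv}, applied to $f_if_j$, no two of them do. So they are powers of three distinct variables, and the leading monomial of every polynomial in $K[f_1,f_2,f_3]$ is a product of them. Hence they are $z_1,z_2,z_3$, and $[f]=[z]$.
\end{proof}

A \emph{path} is a sequence of tame frames in which each \emph{step} is a right multiplication by an elementary automorphism. Consider paths avoiding the frames $f$ with $[f]=[z]$. Regard $S([f])$ as a vertex or a side of a triangle with vertices $1,2,3$. To each step $f\to f'$ attach a \emph{label} from the nonempty set $S([f])\cap S([f'])$. Send the step to the path which goes from the centre of $S([f])$ through the label to the centre of $S([f'])$.

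Up to homotopy in the boundary of the triangle, the result does not depend on the label. So every closed path has a \emph{winding number} around $z$, which can be read off from its cyclic sequence of labels.

\begin{lm}\label{dim}
If $R$ has positive Krull dimension, then $G(R)\to TA_3(R)$ is not injective.
\end{lm}

\begin{proof}
Choose a quotient domain $D$ of $R$ and an element $t\in R$ whose image in $D$ is a nonzero nonunit. Let $K$ be the fraction field of $D$, and let $z=(tx_1+x_2^2,x_2,x_3)$. No frame $f$ over $D$ has $[f]=[z]$, since otherwise $t$ would divide all $\partial f_i/\partial x_1$. So every relation in $TA_3(D)$ has a winding number.

This number is zero for the closed paths given by (\ref{r1})--(\ref{r3}), starting at any frame over $D$. For (\ref{r1}) and (\ref{r2}), one component never changes, so one label serves throughout. For (\ref{r3}), the three steps of $(kl)$ keep one component, and $[f\cdot(kl)]=[f]$. So the labels can be chosen in the pattern $a,a,a,b,a',a',a',b$. Thus all consequences of (\ref{r1})--(\ref{r3}) have winding number zero.

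Now put
\[
\theta=\s(3,1,z_1),\qquad \eta=\s(1,1,-2x_2x_3-tx_3^2)\,\s(2,1,tx_3),\qquad \tau=\s(3,1,z_1^2).
\]
As in \cite{Sm}, the word $\psi=\theta\eta\theta^{-1}\eta^{-1}$ is the Nagata automorphism
\[
(x_1-2x_2z_1-tz_1^2,\ x_2+tz_1,\ x_3).
\]
It fixes $z_1$, so $\psi\tau=\tau\psi$ in $TA_3(R)$.

Let $p$ be the path from $\mathrm{id}$ to $\psi$ given by this word over $D$. The relation $\psi\tau=\tau\psi$ gives the following closed path: $p$, the step $\psi\to\psi\tau$, the path $\tau p$ backwards, and the step $\tau\to\mathrm{id}$. Along $p$ the third component is $z_3$ or $z_3+z_1$, and we use the label $3$. The next step keeps $z_2+tz_1$, and along $\tau p$ the third component has leading monomial $z_1^2$. For all these steps we use the label $1$. The last step keeps $z_2$, and we use the label $2$. The winding number is $\pm1$. So the relation fails in $G(D)$, and hence in $G(R)$.
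\end{proof}

\begin{proof}[Proof of Theorem \ref{ring}]
Sufficiency follows from Theorem \ref{field} and Lemma \ref{vnr}. Conversely, suppose that $G(R)\to TA_3(R)$ is injective. By Lemma \ref{dim}, $R$ has dimension $0$.

Suppose that $t\neq0$ and $t^2=0$. Choose a maximal ideal $\mathfrak m$ with $t\ne0$ in $R_{\mathfrak m}$. If $R/\mathfrak m$ has characteristic $0$, then $R_{\mathfrak m}$ is a $\mathbb Q$-algebra, and Lemma \ref{nil} applies. If it has characteristic $p$, then $p^r=0$ in $R_{\mathfrak m}$ for some $r$. Then $t\notin p^rR$, and Lemma \ref{zd} applies with $t'=t$. Hence $R$ is reduced, and so it is von Neumann regular.

If $R$ is not a $\mathbb Q$-algebra, some maximal ideal $\mathfrak m$ contains a prime number $p$. If moreover $R$ is not a field, it has an idempotent $e\neq1$ outside $\mathfrak m$. Then $e\notin pR$, and Lemma \ref{zd} applies with $t=e$ and $t'=1-e$.
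\end{proof}

\section{Relations of bounded length}

The \emph{length} of a relation is the number of elementary automorphisms in it. Their degrees are not restricted. For example, (\ref{r1})--(\ref{r3}) have lengths $3$, $4$ and $8$.

\begin{theor}\label{long}
Let $R$ be an integral domain of characteristic $0$ which is not a field. Then there is no $\ell$ such that the relations of length at most $\ell$ define $TA_3(R)$.
\end{theor}

Let $K$ be the fraction field of $R$. The complex $\mathcal C$ of \cite{L,LP1} has as vertices the spaces $[f_1]\subset[f_1,f_2]\subset[f_1,f_2,f_3]$, where $f\in TA_3(K)$. Here brackets denote the span together with $1$, and each such flag is a triangle. We use the linear isoperimetric inequality by which Lamy and Przytycki prove that $\mathcal C$ is hyperbolic \cite[Theorem B and Section 6]{LP1}.

\smallskip
(F3) \emph{There is a constant $C_0$ such that every embedded edge loop of length $r$ in $\mathcal C$ bounds a disc diagram with at most $C_0r$ triangles.}
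\smallskip

The plan is to find a frame $z$ so far from $TA_3(R)$ that short relations cannot wind around it, and then to construct a relation which does.

\begin{lm}\label{far}
For every $N\geq3$ there is $z\in TA_3(K)$ such that, for all $f\in TA_3(R)$, the distance from $[z]$ to $[f]$ in the $1$-skeleton of $\mathcal C$ is at least $N/2$.
\end{lm}

\begin{proof}
Choose a nonzero nonunit $t\in R$ and a valuation ring $O\supseteq R$ of $K$ in which $t$ is not a unit. Let $k$ be its residue field. Put
\[
(X_{N+1},X_{N+2},X_{N+3})=(x_1,x_2,tx_3),\qquad X_j=X_{j+3}-X_{j+1}X_{j+2}\quad(1\leq j\leq N),
\]
and $z=(X_1,X_2,X_3)$. Any three consecutive $X_j$ generate the same $O$-algebra $O[X]$. Reductions are taken in the corresponding algebra $k[X]$.

Let $P\in k[X]$ be invariant and nonconstant. Let $P_j$ be its leading form for the total degree in $X_j,X_{j+1},X_{j+2}$. For $1\le j\leq N$, let $\widetilde P_j$ be its leading form for the weights $2,1,1$ on these variables; then $X_{j+3}$ is homogeneous of weight $2$. Call $j$ \emph{left} if $X_j$ divides $\widetilde P_j$, and \emph{right} if $X_{j+3}$ divides $\widetilde P_j$.

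No index is both left and right. Otherwise, by Lemma \ref{inv}, a nontrivial action would fix $X_j$ and $X_{j+3}$, hence $X_{j+1}X_{j+2}$, and hence all the variables. Comparing the degrees, we also see that
\begin{align*}
P_j&=\widetilde P_j|_{X_j=0}&&\text{if $j$ is not left},\\
P_{j+1}&=\widetilde P_j|_{X_j=-X_{j+1}X_{j+2}}&&\text{if $j$ is not right}.
\end{align*}
Both right-hand sides lie in $k[X_{j+1},X_{j+2}]$.

If $j<N$ is left, then $X_{j+1}X_{j+2}$ divides $P_{j+1}$, so $j+1$ is left. Similarly, if $j>1$ is right, then $j-1$ is right. Suppose that none of $j-1,j,j+1$ is left or right. Then, up to scalars, $P_j$ is a power of $X_{j+1}$ and $P_{j+1}$ is a power of $X_{j+2}$. This is impossible, because they are congruent modulo $X_{j+1}X_{j+2}$. So the right indices come first, the left ones come last, and at most two lie in between.

Let $\rho(P)$ be the number of right indices. If $PP'$ is invariant, then no index is left for one factor and right for the other. Hence $|\rho(P)-\rho(P')|\leq2$.

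For a nonconstant polynomial $h$ lying in a vertex of $\mathcal C$, let $\rho(h)$ be the value of $\rho$ on the reduction of $h-h(0)$. If $h,h'$ lie in one vertex, then $(h-h(0))(h'-h'(0))$ is invariant. By Lemma \ref{inv}(b), $|\rho(h)-\rho(h')|\leq2$. Adjacent vertices are nested, so $\rho$ changes by at most $2$ along an edge.

Clearly $\rho(z_1)=0$. If $f\in TA_3(R)$, then some $f_i$ does not lie in $O[X]$, because $x_3$ does not. The terms of $f_i$ free of $X_{N+3}$ have coefficients in $R$. So the reduction of $f_i-f_i(0)$ is divisible by $X_{N+3}$, and $\rho(f_i)=N$.
\end{proof}

The next lemma is a nonlinear version of the dilation argument of Suslin \cite{Su}.

\begin{lm}\label{dil}
Let $z\in TA_3(K)$, let $T$ be an indeterminate, and let $\g(T)=\s(i,1,Th)$, where $h$ has coefficients in $K[T]$. Then $z\g(bT)z^{-1}\in TA_3(R[T])$ for some nonzero $b\in R$.
\end{lm}

\begin{proof}
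Call an element $\g(T)\in TA_3(K[T])$ \emph{$z$-good} if it satisfies this conclusion. It then does so for all multiples of $b$. So the $z$-good elements form a group.

The lemma is clear for $z=\mathrm{id}$. By (\ref{conj}), every element of $TA_3(K)$ is a product of diagonal maps, permutations and maps $\s(1,1,q(x_2))$. It suffices to pass from $z$ to $z\tau$, where $\tau$ is one of these. Note that $\g$ is $z\tau$-good if and only if $\tau\g\tau^{-1}$ is $z$-good. So only $\tau=\s(1,1,q(x_2))$ needs attention.

Let $\g=\s(i,1,Th(x_j))$ with $(i,j)\neq(2,1)$. Then $\tau$ and $\g$ are unitriangular for a common ordering of the variables, and $\tau\g\tau^{-1}\equiv\mathrm{id}$ modulo $T$. Hence $\tau\g\tau^{-1}$ is a product of three maps $\s(i',1,Th')$, and $\g$ is $z\tau$-good.

Setting $T=1$, we see that the constant map $\s(2,1,ax_3)$ is $z\tau$-good for some $a\neq0$. By (\ref{comm}), $\s(2,1,Th(x_1))$ is a commutator of this map and $\s(3,1,a^{-1}Th(x_1))$, so it is $z\tau$-good too. Setting $T=1$ again, all maps $\s(j,1,ax_l)$ are $z\tau$-good for $a$ in some nonzero ideal of $R$. This ideal is infinite, so (\ref{conj}) gives the assertion for arbitrary $h$.
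\end{proof}

\begin{proof}[Proof of Theorem \ref{long}]
Fix $\ell$, and take $z$ from Lemma \ref{far} with $N$ large.

\emph{Short relations do not wind around $z$.} Send each vertex $V\neq[z]$ of $\mathcal C$ to the centre of $S(V)$, and extend linearly. By Lemma \ref{sper}, this maps the subcomplex spanned by these vertices to the boundary of the triangle. A closed path of length at most $\ell$ in $TA_3(R)$ gives an edge loop of length at most $2\ell$ in $\mathcal C$, and its winding number is the degree of the image of this loop. Split the loop into embedded loops and backtracks. By (F3), it contracts within distance $2C_0\ell$ of its vertices. For large $N$ the contraction avoids $[z]$. Hence all consequences of the relations of length at most $\ell$ have winding number zero.

\emph{Some relation winds around $z$.} Take six indeterminates $T_{ij}$, $i\neq j$. Let $\g_{ij}$ send $z_i$ to $z_i+bT_{ij}z_j^2$ and fix the other two components of $z$. By Lemma \ref{dil}, for a suitable $b\neq0$ there is a path $p_{ij}$ over $R[T_{ij}]$ from $\mathrm{id}$ to $\g_{ij}$. Neighbours in the cyclic sequence
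\[
\g_{12},\ \g_{13},\ \g_{23},\ \g_{21},\ \g_{31},\ \g_{32}
\]
commute. For neighbours $\g,\g'$ with paths $p,p'$, go from $\g$ to $\g\g'$ along $\g p'$, and then back to $\g'$ along $\g'p$. We obtain a closed path. It consists of three arcs $W_1,W_2,W_3$, where $W_i$ is made of translates by the two maps $\g_{ij}$.

Let $h(z_i,z_j,z_l)$ be a nonzero polynomial whose coefficients do not involve $T_{ij}$, and let $\tilde h$ be its leading form for the weights $2,1,1$. The form of highest total degree in $\g_{ij}(h)$ is $\tilde h(bT_{ij}z_j^2,z_j,z_l)\neq0$. So $z_i$ divides the leading monomial of no component of any frame in $W_i$. Since $R$ is infinite, we can specialize the $T_{ij}$ in $R$ without changing any of these leading monomials.

Label each step by a variable from the leading monomial of an unchanged component. Then $W_i$ does not use the label $i$. The two steps adjacent to the junction of $W_i$ and $W_j$ use the third label. Hence $W_1,W_2,W_3$ run through the three sides of the triangle in turn, and the winding number is $\pm1$. The corresponding relation in $TA_3(R)$ does not follow from those of length at most $\ell$.
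\end{proof}

By Theorems \ref{field} and \ref{long}, a domain $R$ of characteristic $0$ is a field if and only if $TA_3(R)$ is defined by relations of bounded length. The characteristic enters the proof of Theorem \ref{long} through (F3) and Lemma \ref{dil}. We conclude with two questions.

\begin{prob}
Does Theorem \ref{long} hold for domains of positive characteristic?
\end{prob}

\begin{prob}
Is $TA_3(\mathbb Q[t]/(t^2))$ defined by relations of bounded length?
\end{prob}

\end{document}
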